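\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\Q{{\mathbb Q}}
\def\kX{k\langle X\rangle}
\def\ot{\otimes}

\begin{document}

\title{The solution of the conjugacy problem and of the two-generator
L\"uroth problem for the free skew field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be the free skew field over a field $k$, that is, the skew field of
noncommutative rational functions. We prove that the conjugacy problem in $F$
is solvable, for single elements and for tuples, whenever $k$ is computable.
In characteristic zero two elements are conjugate exactly when they satisfy a
finite list of explicit equalities, and a conjugating element is then given by
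a noncommutative determinant. Over $\Q$ this test runs in deterministic
polynomial time.

The case of tuples rests on a second result, valid over every field: any two
noncommuting elements of $F$ are free generators of a free skew subfield.
\end{abstract}

\section{Introduction}

Identities between noncommutative birational transformations tend to hold only
up to conjugation. This happens for the relations of the plane Cremona group,
lifted to noncommuting variables by Usnich \cite{U}. It also happens for the
periodicity of a transformation of $3\times3$ matrices, conjectured by
Kontsevich \cite{K} and proved by Iyudu and Shkarin \cite{IS}. The proof in
\cite{IS} has two steps. Some entries are normalised to $1$, which turns
equivalence under diagonal matrices into simultaneous conjugacy. Then a
noncommutative determinant is found which performs the conjugation, so that
only equalities remain to be checked.

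Equalities can be checked mechanically, because the word problem in the free
skew field is solvable \cite{C73,CR}. Over $\Q$ it is even solvable in
polynomial time \cite{GGOW,IQS}. The conjugating element of \cite{IS}, on the
other hand, came out of a calculation special to that map. The authors remark
in passing that the following general question was completely open.

\medskip\noindent
{\bf Problem 1} (conjugacy). {\it Is there an algorithm which decides whether
two given elements, or two given tuples of elements, of the free skew field
are conjugate?}
\medskip

The closest work we know concerns polynomials. Two noncommutative polynomials
are intertwined by a nonzero polynomial if and only if they have the same
eigenvalues on all matrices; see Shamovich and Vol\v ci\v c
\cite[Section~4]{SV} and the references there.

For tuples, Problem~1 leads to a question about skew subfields. The free
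L\"uroth problem \cite[pp.~183, 206]{Sch} asks whether every skew subfield of
a free skew field is free. Derksen and Vol\v ci\v c \cite{DV} recently showed
that the answer is negative, and that even a commutative subfield need not be
rational. In a free {\it algebra}, however, two noncommuting elements always
generate a free subalgebra \cite{C06}, although subalgebras in general are not
free. This leaves the following case.

\medskip\noindent
{\bf Problem 2} (two generators). {\it Do two noncommuting elements of the
free skew field always generate a free skew field?}
\medskip

We answer both questions in the affirmative. To the best of our knowledge, it
was not known before that such a pair generates even a free algebra.

Throughout, $k$ is a field, $X=\{x_1,\dots,x_g\}$ with $g\geq2$, and $F$ is the
universal skew field of fractions of the free algebra $\kX$. A {\it linear
matrix} is a matrix $A=A_0+A_1x_1+\dots+A_gx_g$ with $A_i$ over $k$. Every
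$f\in F$ has a {\it linear representation}
$$
f=uA^{-1}v,
$$
where $A$ is a linear $m\times m$ matrix invertible over $F$, and the row $u$
and the column $v$ have entries in $k$. We call $m$ the {\it size}. A rational
expression is easily converted into a linear representation \cite{CR}, and our
algorithms take their input in this form.

\begin{theorem}\label{main}
Let $k$ be a computable field of any characteristic. There is an algorithm
which, given $f_1,\dots,f_r,h_1,\dots,h_r\in F$, decides whether there is a
nonzero $z\in F$ with $zf_lz^{-1}=h_l$ for all $l$, and finds such a $z$ if it
exists.
\end{theorem}

For single elements the answer can be written down. Given a linear
representation of $f$, let $a_1,\dots,a_m$ be the entries of the row $uA^{-1}$
and let $b_{i1},\dots,b_{im}$ be the entries of the column $-A_iA^{-1}v$. Set
\begin{equation}\label{gam}
\gamma_{i,n}(f)=\sum_{j=1}^m b_{ij}\,f^n\,a_j\qquad(1\leq i\leq g,\ n\geq0).
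\end{equation}
These elements turn out not to depend on the representation.

\begin{theorem}\label{single}
Let $k$ have characteristic zero, and let $f\in F\setminus k$ and $h\in F$ have
linear representations of sizes $m$ and $m'$. Then $f$ and $h$ are conjugate if
and only if
\begin{equation}\label{test}
\gamma_{i,n}(f)=\gamma_{i,n}(h)\quad\text{for $1\leq i\leq g$ and
$0\leq n<m+m'$.}
\end{equation}
For $k=\Q$, conjugacy of two elements of $F$ is decidable in deterministic
polynomial time.
\end{theorem}

We make no claim about the running time for tuples or in positive
characteristic. The next theorem settles Problem~2.

\begin{theorem}\label{two}
Let $k$ be any field and let $f,h\in F$ with $fh\neq hf$. Then $y_1\mapsto f$,
$y_2\mapsto h$ extends to an embedding into $F$ of the free skew field over $k$
on $y_1,y_2$.
\end{theorem}

It enters the proof of Theorem~\ref{main} through a linear bound on the size of
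a conjugating element.

\begin{proposition}\label{bound}
Let $f_1,f_2,h_1,h_2\in F$ have linear representations whose sizes add up to
$m$, and let $h_1h_2\neq h_2h_1$. Then every $z\in F$ with $zf_1=h_1z$ and
$zf_2=h_2z$ has a linear representation of size at most $m+1$.
\end{proposition}

Our method resembles the two steps of \cite{IS}. The
equalities (\ref{test}) give a linear relation between the rows of a
Vandermonde matrix. Once one coefficient of a suitable relation is normalised
to $1$, the others are forced to be conjugating elements, and they are
noncommutative determinants (Proposition~\ref{formula}).

Several tools are borrowed. The derivations $\partial_i$ below are the
components of the universal derivation \cite{Sch}, known in free probability as
free difference quotients \cite{V}. The expression (\ref{gam}) is a cyclic
derivative in the sense of Rota, Sagan and Stein \cite{RSS}.
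Lemma~\ref{rel} is an algebraic form of an argument of Mai, Speicher and Yin
\cite{MSY}, and the passage from it to a common inner derivation is in the
spirit of Peterson and Thom \cite{PT}. Lemma~\ref{norm} belongs to the theory
of Vandermonde matrices over skew fields \cite{Lam}, and Lemma~\ref{size} is a
relative of the description of minimal representations in \cite{CR}.

Section~\ref{s2} collects preliminaries and Section~\ref{s3} proves
Theorem~\ref{two}. Section~\ref{s4} constructs the conjugating element. The
remaining proofs are in Section~\ref{s5}, and Section~\ref{s6} gives two
consequences.

\section{Preliminary facts and centralizers}\label{s2}

Tensor products are over $k$ unless marked otherwise, and $\bar k$ is the
algebraic closure of $k$. We use three groups of known facts.

\medskip\noindent
{\bf (A) Full matrices} \cite[Sections 5.8 and 7.5]{C06}. An $n\times n$ matrix
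over $\kX$ is {\it full} if it is not the product of an $n\times(n-1)$ and an
$(n-1)\times n$ matrix. It is invertible over $F$ if and only if it is full. A
homomorphism from $\kX$ to a $k$-algebra which makes all full linear matrices
invertible extends to $F$. A linear $n\times n$ matrix $L$ fails to be full if
and only if, for some $S_1,S_2\in{\rm GL}_n(k)$, the matrix $S_1LS_2$ has an
$r\times s$ block of zeros with $r+s>n$.

\medskip\noindent
{\bf (B) Series.} Let $G$ be the free group on $X$ with a bi-invariant order.
For every skew field $D$ the Malcev--Neumann series form a skew field $D((G))$.
By Lewin's theorem \cite{L}, $F$ is the skew subfield of $k((G))$ generated by
$k$ and $X$.

If $D$ is a division $k$-algebra, then expansion in a $k$-basis of $D$ shows
that $F\ot D$ embeds in $D((G))$. In particular, $F\ot D$ is a domain. For a
commutative extension $\Omega$ of $k$, the ring $F\ot\Omega$ is therefore a
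subring of the free skew field $F_\Omega$ over $\Omega$. The two coincide when
$\Omega$ is algebraic over $k$, since a domain of finite dimension over a skew
field is a skew field. As $F\ot\bar k$ is a domain, every $f\in F\setminus k$
is transcendental over $k$.

\medskip\noindent
{\bf (C) Generic matrices.} Take $g$ generic $N\times N$ matrices, and let
$\Omega$ be the algebraic closure of the field generated over $k$ by their
entries. By Amitsur's theorem \cite[Chapter~3]{Ro}, these matrices and $\bar k$
generate a division algebra $\Delta_N\subset M_N(\Omega)$ of dimension $N^2$
over its centre. A full linear $n\times n$ matrix is invertible at the generic
matrices for every $N\geq n$ \cite{DM}.

By the universal property of $F$, evaluation at the generic matrices is a
homomorphism $f\mapsto\hat f$ from a subalgebra $F_N\subset F$ to $\Delta_N$.
Every finite subset of $F$ lies in $F_N$ for all large $N$. Applying this to
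$\{f,f^{-1}\}$, we see that for a fixed $f\neq0$ the matrix $\hat f$ is
invertible for all large $N$.

\subsection{Derivations}

Let $R=F\ot F^{\rm op}$, so that $(c\ot e)(a\ot b)=ca\ot be$. By (B), $R$ is a
domain. We view it as an $F$-bimodule by $cTe=(c\ot e)T$. The map
$$
d:F\to R,\qquad d(f)=f\ot1-1\ot f,
$$
is a derivation with kernel $k$, and $fT-Tf=d(f)T$ for $T\in R$.

There are also $k$-linear derivations $\partial_i:F\to R$ with
$\partial_ix_j=\delta_{ij}\,1\ot1$. To obtain them, apply (A) to the
homomorphism $x_j\mapsto(x_j,\delta_{ij}\,1\ot1)$ into the square-zero
extension of $F$ by the bimodule $R$. Differentiating $f=uA^{-1}v$ gives
\begin{equation}\label{der}
\partial_if=-uA^{-1}\ot A_iA^{-1}v=\sum_{j=1}^m a_j\ot b_{ij},
\end{equation}
where the middle term is summed over the inner matrix index. We need two
identities:
\begin{align}
d(f)&=\sum_{i=1}^g(\partial_if)\,d(x_i),\label{fund}\\
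(\partial_j\ot{\rm id})\,\partial_if&=({\rm id}\ot\partial_i)\,\partial_jf.
\label{coass}
\end{align}
The two sides of (\ref{fund}) are derivations which agree on $X$. Both sides of
(\ref{coass}) equal $uA^{-1}\ot A_jA^{-1}\ot A_iA^{-1}v$.

For a commutative field $E$ with $k\subset E\subset F$, define
$$
\pi_E:R\to F\ot_EF,\qquad \pi_E(a\ot b)=b\ot a.
$$
Its kernel is spanned by the elements $ca\ot b-a\ot bc$ with $c\in E$. That is,
$\ker\pi_E=\sum_{c\in E}d(c)R$.

\begin{lemma}\label{nonzero}
Let $f\in F\setminus k$ and let $E\subset F$ be a finite separable field
extension of $k(f)$. Then $\pi_E(\partial_if)\neq0$ for some $i$.
\end{lemma}

\begin{proof}
The ring $E\ot E$ is a commutative subring of $R$. The kernel of
$E\ot E\to E\ot_{k(f)}E$ is generated by $d(f)$, because $d(f)$ divides
$d(p(f))$ for every rational function $p$. Let $\mu(a\ot b)=ab$, and let
$e\in E\ot E$ be a preimage of the separability idempotent of $E$ over $k(f)$.
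Then $\mu(e)=1$, and $e\,d(c)\in d(f)R$ for all $c\in E$.

Suppose that all $\partial_if$ lie in $\ker\pi_E$. Then
$e\,\partial_if=d(f)T_i$ for some $T_i\in R$, and (\ref{fund}) gives
$$
d(f)\,e=e\,d(f)=d(f)\sum_iT_i\,d(x_i).
$$
Since $R$ is a domain, $e=\sum_iT_i\,d(x_i)$. But
$\mu\bigl((a\ot b)\,d(x_i)\bigr)=ax_ib-ax_ib=0$. Hence $\mu(e)=0$, a
contradiction.
\end{proof}

\subsection{Commutative subfields}

\begin{lemma}\label{PI}
If a $k$-subalgebra $B\subset F$ embeds in the ring of $n\times n$ matrices
over a commutative field, then $B$ is commutative.
\end{lemma}

\begin{proof}
By the Amitsur--Levitzki theorem, $B$ satisfies the standard identity of degree
$2n$. This identity is multilinear and fails for $N\times N$ matrices when
$N>n$ \cite[Section~1.4]{Ro}.

Suppose that $f,h\in B$ do not commute. By (C) there is a prime $N>n$ for which
$\hat f$ and $\hat h$ are defined and do not commute. Let $Z$ be the centre of
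$\Delta_N$. In the chain of division algebras
$Z\subsetneq Z[\hat f]\subsetneq Z[\hat f,\hat h]\subset\Delta_N$, each
dimension over $Z$ divides the next. Since $N$ is prime,
$Z[\hat f,\hat h]=\Delta_N$. Thus $\Delta_N$ is spanned over $Z$ by values of
elements of $B$. So the identity holds in $\Delta_N$ and in
$\Delta_N\ot_Z\bar Z\cong M_N(\bar Z)$, a contradiction.
\end{proof}

Let $C(f)$ be the centralizer of $f$ in $F$. The next statement goes back to
Cohn \cite{C78}. In our setting its proof takes a few lines.

\begin{lemma}\label{cent}
If $f\in F\setminus k$, then $C(f)$ is a commutative field of finite degree
over $k(f)$.
\end{lemma}

\begin{proof}
Let $\pi=\pi_{k(f)}$. By Lemma~\ref{nonzero}, for some $i$ we can write
$\pi(\partial_if)=\sum_{s=1}^r\beta_s\ot\alpha_s$, where $r\geq1$,
$\alpha_1\neq0$ and the $\beta_s$ are right linearly independent over $k(f)$.
Let $c\in C(f)$. Differentiating $cf=fc$ gives
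$d(c)\,\partial_if=d(f)\,\partial_ic\in\ker\pi$. That is,
$$
\sum_s\beta_s\ot c\alpha_s=\sum_s\beta_sc\ot\alpha_s
\quad\text{in }F\ot_{k(f)}F.
$$
Hence $c\alpha_1\in\sum_sk(f)\alpha_s$. So $C(f)$ is a division algebra of
dimension at most $r$ over its central subfield $k(f)$. Apply Lemma~\ref{PI} to
its regular representation.
\end{proof}

\section{Noncommuting pairs: proof of Theorem~\ref{two}}\label{s3}

We first turn a rational relation between two elements into a linear relation
between their derivatives.

\begin{lemma}\label{rel}
Let $f,h\in F\setminus k$. Suppose that $y_1\mapsto f$, $y_2\mapsto h$ does not
extend to the free skew field on $y_1,y_2$. Then there are $P,Q\in R$ with
$Q\neq0$ such that
\begin{equation}\label{PQ}
P\,\delta(f)+Q\,\delta(h)=0\quad\text{for every $k$-linear derivation
$\delta:F\to R$.}
\end{equation}
\end{lemma}

\begin{proof}
By (A) there is a full matrix $L=L_0+L_1y_1+L_2y_2$ such that $L(f,h)$ is
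singular over $F$. Choose one of the least size $n$. Take a nonzero row $w$ and
a nonzero column $v$ over $F$ with $wL(f,h)=0$ and $L(f,h)v=0$. After
multiplying $L$ on both sides by invertible matrices over $k$, we may assume
that the nonzero entries of $w$ are $w_1,\dots,w_r$, that those of $v$ are
$v_1,\dots,v_s$, and that each of the two lists is linearly independent over
$k$.

Apply $\delta$ to $L(f,h)v=0$ and multiply by $w$ on the left. This gives
(\ref{PQ}) with
$$
P=\sum_{j,l}(L_1)_{jl}\,w_j\ot v_l,\qquad Q=\sum_{j,l}(L_2)_{jl}\,w_j\ot v_l.
$$
Suppose that $Q=0$. Taking $\delta=d$, we get $P\,d(f)=0$, and so $P=0$. Then
the upper left $r\times s$ blocks of $L_1$ and $L_2$ vanish. So does that of
$L_0$, since it annihilates $(v_1,\dots,v_s)^T$. As $L$ is full, its first $s$
columns are independent over the free skew field on $y_1,y_2$. Therefore the
$(n-r)\times s$ block below the block of zeros contains a full $s\times s$
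submatrix. Its value at $(f,h)$ annihilates $(v_1,\dots,v_s)^T$. Since
$s\leq n-r<n$, this contradicts the choice of $n$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{two}$]
A homomorphism of skew fields is injective, so only the existence of the
extension is in question. Suppose that $fh\neq hf$ and that there is no
extension. Take $P$ and $Q$ from Lemma~\ref{rel}. We shall construct a faithful
matrix representation of the $k$-algebra $B$ generated by $f$ and $h$, in
contradiction with Lemma~\ref{PI}.

\smallskip
{\it Step 1: the choice of $i$ and $N$.} By Lemma~\ref{nonzero} we can fix $i$
with $\sum_jb_{ij}\ot a_j\neq0$ in $F\ot_{k(f)}F$. Hence there is a left
$k(f)$-linear map $\chi:F\to k(f)$ such that
$$
\beta=\sum_jb_{ij}\,\chi(a_j)\neq0.
$$
Multiplying $\chi$ by a common denominator, we may assume that
$\chi(a_j)=p_j(f)$ for polynomials $p_j$. Write $Q=\sum_sq_s\ot q'_s$, with the
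$q_s$ linearly independent over $k$ and all $q_s'\neq0$. By (C) we can choose
$N$ so large that
\begin{itemize}
\item $f$, $h$, all $b_{ij}$ and all $q'_s$ lie in $F_N$, while $P$ and
$\partial_ih$ lie in $R_N=F\ot F_N^{\rm op}$;
\item the values of $fh-hf$, of $\beta$ and of all $q'_s$ are invertible.
\end{itemize}
In particular, $\hat f$ is not a scalar matrix. Let $\Omega$ be as in (C), and
put $F_0=F\ot\Omega\subset F_\Omega$.

\smallskip
{\it Step 2: two equations with a common solution.} The ring $R_N$ acts on
$M_N(F_\Omega)$ by
$$
(a\ot b)\cdot\xi=a\,\xi\,\hat b.
$$
We claim that $Q$ acts bijectively. The entries of $\hat b$ are central in
$F_\Omega$, so $(Q\cdot\xi)^T=H\xi^T$, where $H=\sum_sq_s(\hat q'_s)^T$. The
transposes of the elements of $\Delta_N$ form a division algebra $D$. By (B),
$H$ is a nonzero element of the skew field $D((G))\subset M_N(\Omega((G)))$.
Thus $H$ is invertible over $\Omega((G))$, and therefore over its skew subfield
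$F_\Omega$. This proves the claim. The same argument applies to
$d(f)=f\ot1-1\ot f$.

Let $\xi\in M_N(F_\Omega)$ be the solution of
$d(f)\cdot\xi=(\partial_if)\cdot I$, where $I$ is the identity matrix. Using
(\ref{PQ}) for $\delta=d$ and then for $\delta=\partial_i$, we get
$$
Q\,d(h)\cdot\xi=-P\,d(f)\cdot\xi=-P\,(\partial_if)\cdot I
=Q\,(\partial_ih)\cdot I.
$$
We may cancel $Q$. Thus
\begin{equation}\label{syl}
f\xi-\xi\hat f=(\partial_if)\cdot I,\qquad
h\xi-\xi\hat h=(\partial_ih)\cdot I.
\end{equation}
Both right-hand sides have entries in $F_0$.

\smallskip
{\it Step 3: some entry of $\xi$ lies outside $F_0$.} Suppose not. Let
$\eta\in\Omega^N$ be an eigenvector of $\hat f$ with eigenvalue $\lambda$. If
$\lambda$ were in $\bar k$, the singular matrix $\hat f-\lambda$ would belong
to $\Delta_N$ and hence be zero. So $\lambda$ is transcendental over $k$.

Compose $\chi$ with the embedding $k(f)\to\Omega$, $f\mapsto\lambda$, and
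extend the result to an $\Omega$-linear map $\psi:F_0\to\Omega$. It vanishes on
$(f-\lambda)F_0$. Multiplying the first equation of (\ref{syl}) by $\eta$ gives
$$
(f-\lambda)\,\xi\eta=\sum_ja_j\,\hat b_{ij}\eta.
$$
Applying $\psi$ to each entry, we obtain
$$
0=\sum_jp_j(\lambda)\,\hat b_{ij}\eta=\sum_j\hat b_{ij}\,p_j(\hat f)\,\eta
=\hat\beta\eta.
$$
This contradicts the invertibility of $\hat\beta$.

\smallskip
{\it Step 4: the representation.} The quotient $F_\Omega/F_0$ is a vector space
over $\Omega$, on which $F$ acts $\Omega$-linearly from the left. Let $Y$ be
the $\Omega$-span of the images of the entries of $\xi$. It has finite
dimension, and $Y\neq0$ by Step~3. By (\ref{syl}), $fY\subset Y$ and
$hY\subset Y$. Every nonzero element of $F$ acts invertibly on $F_\Omega/F_0$,
so $B$ acts faithfully on $Y$. This is the required representation.
\end{proof}

\section{The invariants $\gamma_{i,n}$ and the conjugating element}\label{s4}

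In this section the characteristic of $k$ is arbitrary. Let $\gamma_i(f)$
denote the sequence $(\gamma_{i,n}(f))_{n\geq0}$.

\begin{lemma}\label{inv}
The sequence $\gamma_i(f)$ depends only on the conjugacy class of $f$.
\end{lemma}

\begin{proof}
Define a bilinear map $\Gamma:R\times F\to F$ by $\Gamma(a\ot b,y)=bya$. By
(\ref{der}), $\gamma_{i,n}(f)=\Gamma(\partial_if,f^n)$, which does not involve
a linear representation. Note that $\Gamma(cTe,y)=\Gamma(T,eyc)$. If
$h=zfz^{-1}$, then
$$
\partial_ih=z(\partial_if)z^{-1}+(\partial_iz)fz^{-1}-h(\partial_iz)z^{-1}.
$$
Therefore
$$
\gamma_{i,n}(h)=\Gamma(\partial_if,\,z^{-1}h^nz)
+\Gamma(\partial_iz,\,fz^{-1}h^n-z^{-1}h^{n+1})=\gamma_{i,n}(f).\qedhere
$$
\end{proof}

\subsection{The normalisation lemma}

Sequences of elements of $F$ form a left vector space over $F$. For $t,e\in F$
put $\sigma(t,e)=(e,te,t^2e,\dots)$. Then (\ref{gam}) reads
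\begin{equation}\label{gs}
\gamma_i(f)=\sum_{j=1}^mb_{ij}\,\sigma(f,a_j).
\end{equation}

\begin{lemma}\label{norm}
Let $\sigma_j=\sigma(t_j,e_j)$ for $0\leq j\leq M$.
\begin{itemize}
\item[\rm(a)] A left linear combination of $\sigma_1,\dots,\sigma_M$ vanishes
if its first $M$ terms vanish.
\item[\rm(b)] If $\sigma_1,\dots,\sigma_M$ are left linearly independent and
$\sigma_0=\sum_{j=1}^Mz_j\sigma_j$, then $t_0z_j=z_jt_j$ for all $j$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\kappa_n\in F^M$ be the column with entries $t_j^ne_j$. Then
$\kappa_{n+1}=T\kappa_n$, where $T={\rm diag}(t_1,\dots,t_M)$ is a right linear
operator. The right spans of $\kappa_0,\dots,\kappa_n$ therefore grow strictly
until they stabilise. So $\kappa_0,\dots,\kappa_{M-1}$ span all the $\kappa_n$,
and a row which annihilates them annihilates every $\kappa_n$.

(b) Deleting the first term of $\sigma_j$ gives $t_j\sigma_j$. Doing this in
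the given relation yields $t_0\sigma_0=\sum_jz_jt_j\sigma_j$. Also
$t_0\sigma_0=\sum_jt_0z_j\sigma_j$. Compare the coefficients.
\end{proof}

\begin{lemma}\label{gnz}
Let $f\in F\setminus k$ have a linear representation of size $m$, and let
$C(f)$ be separable over $k(f)$. Then $\gamma_{i,n}(f)\neq0$ for some $i$ and
some $n<m$.
\end{lemma}

\begin{proof}
Number the $a_j$ so that $\sigma(f,a_1),\dots,\sigma(f,a_r)$ is a basis of the
span of all $\sigma(f,a_l)$, and write
$\sigma(f,a_l)=\sum_{j\leq r}c_{lj}\,\sigma(f,a_j)$. By Lemma~\ref{norm}(b),
$c_{lj}\in C(f)$. The first terms give $a_l=\sum_jc_{lj}a_j$. With
$\beta_{ij}=\sum_lb_{il}c_{lj}$, we have
$$
\pi_{C(f)}(\partial_if)=\sum_{j\leq r}\beta_{ij}\ot a_j,\qquad
\gamma_i(f)=\sum_{j\leq r}\beta_{ij}\,\sigma(f,a_j).
$$
By Lemmas~\ref{cent} and~\ref{nonzero}, some $\beta_{ij}$ is nonzero. For this
$i$ we have $\gamma_i(f)\neq0$, and Lemma~\ref{norm}(a) gives a nonzero term
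with $n<m$.
\end{proof}

\subsection{A closed formula for the conjugating element}

Let $a'_1,\dots,a'_{m'}$ be attached to $h$ in the way the $a_j$ are attached
to $f$. Number both lists so that the sequences $\sigma(f,a_j)$ with $j\leq r$
form a basis of the span of all $\sigma(f,a_j)$, and the sequences
$\sigma(h,a'_j)$ with $j\leq r'$ form a basis of the span of all
$\sigma(h,a'_j)$.

\begin{proposition}\label{formula}
Suppose that $\gamma_i(f)=\gamma_i(h)\neq0$ for some $i$. Then there is a least
$s\leq r'$ such that $\sigma(h,a'_s)$ is a left linear combination of
\begin{equation}\label{list}
\sigma(f,a_1),\dots,\sigma(f,a_r),\ \sigma(h,a'_1),\dots,\sigma(h,a'_{s-1}).
\end{equation}
Let $M=r+s-1$, and let $V$ be the $M\times M$ matrix whose rows consist of the
first $M$ terms of the sequences $(\ref{list})$. Then $V$ is invertible. If
\begin{equation}\label{zz}
(z_1,\dots,z_M)=(a'_s,\ ha'_s,\ \dots,\ h^{M-1}a'_s)\,V^{-1},
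\end{equation}
then $z_jf=hz_j$ for all $j\leq r$, and at least one of $z_1,\dots,z_r$ is
nonzero.
\end{proposition}

\begin{proof}
By (\ref{gs}) the two spans have a nonzero element in common. So the union of
the two bases is dependent, and $s$ exists. By the minimality of $s$, the
sequences (\ref{list}) are independent. Lemma~\ref{norm}(a) shows that the rows
of $V$ are independent too. Hence $V$ is invertible, and (\ref{zz}) lists the
coefficients of $\sigma(h,a'_s)$ with respect to (\ref{list}).
Lemma~\ref{norm}(b) gives $hz_j=z_jf$ for $j\leq r$. These $z_j$ cannot all
vanish, because $\sigma(h,a'_1),\dots,\sigma(h,a'_s)$ are independent.
\end{proof}

\noindent{\bf Remark.} Up to sign, each $z_j$ is the Schur complement of $V$ in
a bordered matrix, that is, a quasideterminant. For example, let $f=x_1x_2$ and
$h=x_2x_1$. Then $\gamma_{1,n}(f)=x_2f^n$ and $\gamma_{1,n}(h)=h^nx_2$. Their
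equality is the relation $\sigma(h,x_2)=x_2\,\sigma(f,1)$, and its coefficient
$x_2$ conjugates $f$ to $h$.

\section{Proof of the main results}\label{s5}

We recall how to compute with linear representations. If $f=uA^{-1}v$ and
$f'=u'A'^{-1}v'$, then
\begin{equation}\label{arith}
\begin{aligned}
f+f'&=\begin{pmatrix}u&u'\end{pmatrix}
\begin{pmatrix}A&0\\0&A'\end{pmatrix}^{-1}\begin{pmatrix}v\\v'\end{pmatrix},\\
ff'&=\begin{pmatrix}u&0\end{pmatrix}
\begin{pmatrix}A&-vu'\\0&A'\end{pmatrix}^{-1}\begin{pmatrix}0\\v'\end{pmatrix}.
\end{aligned}
\end{equation}
Moreover, by (A),
\begin{equation}\label{zero}
f=0\iff\begin{pmatrix}A&v\\u&0\end{pmatrix}\ \text{is not full.}
\end{equation}

\subsection{Proof of Theorem~\ref{single}}

Conjugate elements satisfy (\ref{test}) by Lemma~\ref{inv}. Conversely, assume
(\ref{test}). By (\ref{gs}) and Lemma~\ref{norm}(a),
$\gamma_i(f)=\gamma_i(h)$ for all $i$. In characteristic zero Lemma~\ref{gnz}
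applies, so one of these sequences is nonzero. Proposition~\ref{formula} now
provides a conjugating element.

Let $k=\Q$. Each of $f$, $a_j$ and $b_{ij}$ has a linear representation with
the matrix $A$. So (\ref{arith}) produces, in polynomial time, a representation
of $\gamma_{i,n}(f)$ of size $(n+2)m^2$ for each $n<m+m'$, and similarly for
$h$. Fullness of a linear matrix over $\Q$ is decidable in deterministic
polynomial time \cite{GGOW,IQS}. By (\ref{zero}) we can therefore test whether
all $\gamma_{i,n}(f)$ with $n<m$ vanish. If they do, then $f\in\Q$ by
Lemma~\ref{gnz}, and we test whether $f=h$. Otherwise we test the $g(m+m')$
equalities (\ref{test}).\qed

\subsection{Proof of Proposition~\ref{bound}}

For $z\in F$, let $U(z)$ be the smallest $k$-subspace of $F$ such that
$\partial_iz\in U(z)\ot F$ for all $i$. It is spanned by the elements
$({\rm id}\ot\ell)\,\partial_iz$, where $\ell$ runs over the $k$-linear
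functionals on $F$. By (\ref{der}), $\dim U(z)$ does not exceed the size of any
linear representation of $z$. The next lemma is a converse.

\begin{lemma}\label{size}
Every $z\in F$ has a linear representation of size at most $\dim U(z)+2$.
\end{lemma}

\begin{proof}
By (\ref{coass}),
$$
\partial_j\bigl(({\rm id}\ot\ell)\,\partial_iz\bigr)
=({\rm id}\ot{\rm id}\ot\ell)({\rm id}\ot\partial_i)\,\partial_jz\in U(z)\ot F.
$$
Hence the space $W=k+kz+U(z)$ satisfies $\partial_jW\subset W\ot F$ for all
$j$. Let ${\bf w}=(w_1,\dots,w_n)$ be a basis of $W$ with $w_1=1$. Consider the
$k$-space of all linear $n\times1$ matrices $c$ with ${\bf w}c=0$, and let $L$
be a matrix whose columns form a basis of it.

Suppose that ${\bf y}L=0$ for a row ${\bf y}=(y_1,\dots,y_n)$ over $F$. Then
the rule $\varphi({\bf w}c)={\bf y}c$, for linear columns $c$, defines a
$k$-linear map $\varphi:W+\sum_iWx_i\to F$. It satisfies
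$\varphi(ax_i)=\varphi(a)x_i$ for $a\in W$. For $w\in W$, identity
(\ref{fund}) writes $w\ot1-1\ot w$ as a sum of terms $ax_i\ot b-a\ot x_ib$ with
$a\in W$. The map $a\ot b\mapsto\varphi(a)b$ annihilates each such term. Thus
$\varphi(w)=\varphi(1)w$, that is, ${\bf y}=y_1{\bf w}$.

Now append the column $(1,0,\dots,0)^T$ to $L$. By what we have just shown, the
rows of the new matrix are left linearly independent over $F$. So it has an
invertible $n\times n$ submatrix $A$. The row $u={\bf w}A$ consists of zeros
and ones. Writing $z={\bf w}v$ with $v\in k^n$, we get $z=uA^{-1}v$.
\end{proof}

The following lemma is the place where Theorem~\ref{two} is used.

\begin{lemma}\label{exp}
If $h_1,h_2\in F$ do not commute, then every nonzero finite dimensional
$k$-subspace $U\subset F$ satisfies
$$
\dim(U+h_1U+h_2U)\geq2\dim U+1.
$$
\end{lemma}

\begin{proof}
Let $K(U)$ be the kernel of the map $U^3\to F$,
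$(u_0,u_1,u_2)\mapsto u_0+h_1u_1+h_2u_2$. We have to show that
$\dim K(U)<\dim U$. Let $U$ be a counterexample of the least dimension $n$, and
arrange a basis of $U$ in a column ${\bf u}$. The elements of $K(U)$ correspond
to the linear rows in $y_1,y_2$ whose value at $(h_1,h_2)$ annihilates
${\bf u}$. Form a square matrix $L$ from $n$ such rows, linearly independent
over $k$.

Since $L(h_1,h_2){\bf u}=0$, Theorem~\ref{two} shows that $L$ is not full. By
(A), after recombining the rows and changing the basis of $U$, the matrix $L$
has an $r\times s$ block of zeros with $r+s>n$. In particular, $r,s\geq1$. The
$r$ rows of this block are independent elements of $K(U')$, where $U'$ is
spanned by $n-s$ of the basis vectors. Hence $U'\neq0$ and
$\dim K(U')\geq r>\dim U'$. This contradicts the choice of $U$.
\end{proof}

Let $z$ be as in Proposition~\ref{bound} and put $U=U(z)$. Differentiating
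$h_lz=zf_l$ gives
$$
h_l(\partial_iz)=(\partial_iz)f_l+z(\partial_if_l)-(\partial_ih_l)z.
$$
Applying the maps ${\rm id}\ot\ell$, we get
$$
h_lU\subset U+zU(f_l)+U(h_l)\qquad(l=1,2).
$$
Thus $\dim(U+h_1U+h_2U)\leq\dim U+m$. By Lemma~\ref{exp}, $\dim U\leq m-1$, and
this is also true when $U=0$. Lemma~\ref{size} completes the proof.\qed

\subsection{Proof of Theorem~\ref{main}}

By (B), the free skew field over $\bar k$ is $F\ot\bar k$. The equations
$zf_l=h_lz$ are linear in $z$. Expansion in a $k$-basis of $\bar k$ shows that
they have a nonzero solution in $F\ot\bar k$ if and only if they have one in
$F$. A computable field embeds computably in a computable algebraic closure
\cite{Ra}. So, in deciding the existence of $z$, we may assume that $k$ is
algebraically closed.

By quantifier elimination, we can then decide every first order sentence about
$k$ with given parameters. By (A), fullness of a linear matrix of a given size
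is a first order condition on its coefficients. In particular, (\ref{arith})
and (\ref{zero}) allow us to test equalities in $F$. Therefore, once an element
satisfying given equations is known to exist, it can be found by listing all
linear representations. This applies to $z$, over the original field as well,
so it remains to decide its existence.

\smallskip
{\it Case 1: a single pair $f,h$.} By Lemma~\ref{cent}, an element belongs to
$k$ if and only if it commutes with $x_1$ and $x_2$. If $f$ or $h$ belongs to
$k$, we test whether $f=h$. Suppose that neither does. Test (\ref{test}). If it
fails, then $f$ and $h$ are not conjugate by Lemma~\ref{inv}. If it holds, then
$\gamma_i(f)=\gamma_i(h)$ for all $i$ by Lemma~\ref{norm}(a). If in addition
some element in (\ref{test}) is nonzero, then $f$ and $h$ are conjugate by
Proposition~\ref{formula}.

It remains to treat the case when all elements in (\ref{test}) vanish. By
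Lemma~\ref{gnz}, $k$ has characteristic $p>0$, and the extensions $C(f)/k(f)$
and $C(h)/k(h)$ are inseparable. In a function field of one variable over a
perfect field, every element which is not a $p$-th power is separating
\cite[Proposition~3.10.2]{St}. Hence $f=f_*^p$ and $h=h_*^p$ for some
$f_*,h_*\in F$, which we find by search.

Every $p$-th root of $h$ lies in the field $C(h)$, so it is unique. Therefore
$zfz^{-1}=h$ if and only if $zf_*z^{-1}=h_*$. We repeat the procedure with
$f_*$ and $h_*$. By Lemma~\ref{cent}, $C(f_*)=C(f)$, and
$[C(f):k(f_*)]=[C(f):k(f)]/p$. So the procedure terminates.

\smallskip
{\it Case 2: the $h_l$ commute with each other.} If they all belong to $k$, we
test whether $f_l=h_l$ for all $l$. Otherwise assume that $h_1\notin k$. Use
Case~1 to decide whether some $z$ conjugates $f_1$ to $h_1$. If none does, the
answer is negative. If one does, find it. Suppose that some $z'$ conjugates the
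whole tuple. Then $zz'^{-1}$ lies in $C(h_1)$, which is commutative and
contains every $h_l$. Hence $z$ conjugates the whole tuple too. So it is enough
to test this one element $z$.

\smallskip
{\it Case 3: two of the $h_l$ do not commute.} By Proposition~\ref{bound}, any
solution $z$ has a linear representation $uA^{-1}v$ of size at most $m+1$,
where $m$ is known from the input. For each such size, treat the coefficients
of $u$, $A$ and $v$ as unknowns. By (A), (\ref{arith}) and (\ref{zero}), the
conditions
$$
\text{$A$ is full},\qquad z\neq0,\qquad zf_l-h_lz=0\quad(1\leq l\leq r)
$$
are first order in these unknowns. Thus the existence of $z$ is expressed by a
first order sentence, which we can decide.\qed

\section{Diagonal equivalence and eigenvalues}\label{s6}

Theorem~\ref{main} shows that every proposed identity of the kind proved in
\cite{IS} or \cite{U} can be confirmed or refuted in $F$ by an algorithm.

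\begin{corollary}
Let $k$ be computable. The following questions are decidable.
\begin{itemize}
\item[\rm(a)] Given $n\times n$ matrices $M$ and $M'$ over $F$ with nonzero
entries, are there invertible diagonal matrices $D_1,D_2$ with
$M'=D_1^{-1}MD_2$?
\item[\rm(b)] Is an automorphism of $F$ over $k$, given by the images of
$x_1,\dots,x_g$, inner?
\end{itemize}
\end{corollary}

\begin{proof}
Part (b) is a special case of Theorem~\ref{main}. For (a), put
$\Lambda(M)_{jl}=M_{11}M_{j1}^{-1}M_{jl}M_{1l}^{-1}$. By
\cite[Lemmas~3.1 and~3.2]{IS}, the matrices $D_1,D_2$ exist if and only if the
entries of $\Lambda(M)$ and of $\Lambda(M')$ are simultaneously conjugate.
\end{proof}

Finally, the criterion for polynomials quoted in the introduction has a
counterpart in $F$.

\begin{corollary}
Let $k$ have characteristic zero. Then $f,h\in F$ are conjugate if and only if
their values at generic $N\times N$ matrices have the same characteristic
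polynomial for all large $N$.
\end{corollary}

\begin{proof}
Necessity follows from (C). For sufficiency we may assume that $f\notin k$, the
case of two scalars being clear. Move the $i$-th generic matrix in a direction
$Y$. The derivative of $\hat f$ is $\sum_j\hat a_jY\hat b_{ij}$, so that of
${\rm tr}\,\hat f^{\,n+1}$ is
$(n+1)\,{\rm tr}\bigl(\widehat{\gamma_{i,n}(f)}\,Y\bigr)$. The same holds for
$h$. Hence $\gamma_{i,n}(f)-\gamma_{i,n}(h)$ has value zero for all large $N$,
and it vanishes by (C). Apply Theorem~\ref{single}.
\end{proof}

\end{document}
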